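\documentclass{amsart}
\usepackage{amssymb,amsthm,mathrsfs}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\sF}{{\mathscr F}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Uniformly Localized Invariant Tori]{Limit-Periodic Nonlinear Schr\"odinger Equations With Uniformly Localized Invariant Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that uniform localization can survive a nonlinearity when every lattice site is excited. In every dimension there are limit-periodic potentials for which the discrete nonlinear Schr\"odinger equation has, for every element of the hull and every small amplitude, a uniformly localized invariant torus of full dimension whose amplitudes do not decay in space. The proof rests on a KAM theorem for short-range lattices whose smallness condition is independent of the number of degrees of freedom. Consequently, the rotor, $\phi^4$ and nonlinear Schr\"odinger lattices have translation invariant stationary states of finite entropy per site that are not mixtures of Gibbs states.
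\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the stability of localization under nonlinear perturbations. Its starting point is the strongest form of localization known for linear operators. P\"oschel \cite{p} constructed limit-periodic Schr\"odinger operators whose eigenfunctions decay exponentially with common constants, a property later named ULE \cite{dj}. Damanik and Gan \cite{dg} showed that it can hold with the same constants throughout the hull. For such an operator one may excite all eigenfunctions at once, with equal amplitudes, and no energy is transported. We ask whether these motions persist when the modes interact.

The question goes back to Fr\"ohlich, Spencer, and Wayne \cite{fsw}. They, and later P\"oschel \cite{p2}, found infinite-dimensional invariant tori in disordered lattices, with amplitudes that decay very rapidly in space. Tori with finitely many frequencies were constructed for random and quasi-periodic potentials in \cite{bw,gyz}. Other constructions use a single frequency \cite{ma}, ever more widely separated excited sites \cite{fls}, rapidly growing frequencies \cite{cp}, or rapidly decreasing masses \cite{dfp}. For $N$ identical rotors with short-range coupling, Wayne \cite{w} proved a KAM theorem in which the admissible coupling is a negative power of $N$. These results leave out the regime of statistical mechanics, where the coupling and the energy per site are fixed and the volume tends to infinity.

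There is a simple reason for this. If $n$ neighboring sites have frequencies in $[0,1]$, then two of the $2^n$ subset sums differ by at most $n/(2^n-1)$. Thus there are always exponentially small divisors of order $n$. The distality condition of \cite{p,dg} has no nonlinear counterpart, and the Bruno--R\"ussmann series diverges for every frequency vector.

Our goal is to construct invariant tori in this regime. We do not try to bound all divisors from below. Instead we measure the perturbation by the sum of the $s$-th powers of its Fourier--Taylor coefficients, with $s=1/40$. At each step we choose the next digits of the frequencies so that the resonant terms make up a small part of this sum near every site. These terms are not removed. They are simply passed on to the next step, being as small as the quadratic error. To the best of our knowledge, this gives the first KAM theorem for short-range lattices that holds uniformly in the volume at a fixed coupling and a fixed positive energy per site.

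Several ingredients come from elsewhere. Fractional powers were introduced into localization theory by Aizenman and Molchanov \cite{am}. The obstruction described above was identified for quantum spin chains by Imbrie \cite{i}. He, and De Roeck, Giacomin, Huveneers, and Pro\'sniak \cite{dghp}, address it by probabilistic bounds on products of denominators in one-dimensional diagrammatic expansions. Theorem~1 of \cite{dghp}, which gives localization of a chain of length $L$ with probability at least $e^{-cL}$, is a quantum relative of Theorem~\ref{t.general}(a) below. Potentials with independent random digits on successive scales were used by Chulaevsky \cite{c}. Apart from the norms and the choice of frequencies, our iteration follows \cite{p3}.

\section{Model and Results}

Throughout, $\Lambda$ is $\Z^d$ or a finite quotient of $\Z^d$, and $|x-y|$ is the distance induced by the maximum norm. Norms of vectors in $\C^\Lambda$ are supremum norms, and $\T=\R/2\pi\Z$. For finitely supported $k\in\Z^\Lambda$ we write
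$$
|k|=\sum_y|k_y|,\qquad \|k\|_x=|k|+\diam(\{x\}\cup\supp k).
$$

\begin{defn}
A vector $\nu\in\R^\Lambda$ is \emph{nonresonant} if $k\cdot\nu\neq0$ for every finitely supported $k\ne0$. A family $(F_x)_{x\in\Lambda}$ of functions on $\T^\Lambda$ is \emph{$(\eta,r)$-local} if
$$
F_x(\theta)=\sum_kF_{x,k}e^{ik\cdot\theta}\quad\text{with}\quad\sum_k|F_{x,k}|e^{r\|k\|_x}\le\eta\quad\text{for every }x.
$$
A solution of a lattice equation is \emph{$(C,r)$-stable} if the propagator $M(t)$ of the equation linearized along it obeys
\begin{equation}\label{e.stable}
\|M_{xy}(t)\|\le C(1+|t|)e^{-r|x-y|},\qquad x,y\in\Lambda,\ t\in\R .
\end{equation}
\end{defn}

The bound \eqref{e.stable} is the nonlinear form of uniform dynamical localization. It says that infinitesimal disturbances spread at most logarithmically in time.

We first consider the equation
\begin{equation}\label{e.nls}
i\dot u_x=\eps(\Delta u)_x+V(x)u_x+\beta|u_x|^2u_x,\qquad(\Delta u)_x=\sum_{j=1}^d(u_{x+e_j}+u_{x-e_j}).
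\end{equation}
A Cantor group is a compact, metrizable, totally disconnected Abelian group without isolated points. We assume that $\Z^d$ acts on such a group $\Omega$ by translations $T^x$, freely and with dense orbits. For $d=1$ this means that $T$ is a minimal translation.

\begin{thm}\label{t.main}
Let $\Omega$ be as above and let $r,\eta>0$. For every sufficiently small $\eps>0$ there are $f,g\in C(\Omega,[-1,1])$ and $C<\infty$ with the following properties. Put $V_\omega(x)=f(T^x\omega)$ and $\nu_\omega(x)=g(T^x\omega)$. For every $\omega\in\Omega$, the vector $\nu_\omega$ is nonresonant. For every $\omega\in\Omega$ and $\beta\in[-1,1]$, there is a map $U:\T^{\Z^d}\to\C^{\Z^d}$ such that
\begin{itemize}
\item[(a)] the family $U_x(\theta)-e^{-i\theta_x}$ is $(\eta,r)$-local;
\item[(b)] for every $\theta$, the function $u(t)=e^{-i\beta t}U(\theta+t\nu_\omega)$ is a $(C,r)$-stable solution of \eqref{e.nls} with $V=V_\omega$.
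\end{itemize}
\end{thm}

\begin{remark}
Let $\eta$ be small. Then $U$ is an embedding, and $||u_x(t)|-1|\le\eta$ for all $x$ and $t$. The potential does not depend on $\beta$. Hence, after rescaling $u$, the equation with $\beta=\pm1$ has such a torus at every amplitude in $(0,1]$.

For $\beta=0$, the coefficient of $e^{-i\theta_y}$ in $U$ is an eigenfunction of $\eps\Delta+V_\omega$ with eigenvalue $\nu_\omega(y)$. By (a), these eigenfunctions are uniformly localized and form a matrix close to the identity, so they are complete. Thus the theorem contains the ULE statement of \cite{dg}, and it does not need the growth condition $\mathscr A$ imposed there on $\Omega$.
\end{remark}

If the nonlinearity dominates the coupling, the frequencies can be tuned by the amplitudes alone, and the potential may be arbitrary. Consider, in action-angle variables,
\begin{equation}\label{e.ham}
H=\sum_{x\in\Lambda}\big(V(x)J_x+E(J_x)+\eps\Phi_x(J,\Theta)\big).
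\end{equation}
Here $E$ is real analytic near a point $J^*$ with $E''(J^*)\neq0$. The $\Phi_x$ are the translates of a function of finitely many pairs $(J_y,\Theta_y)$ that is real analytic for $J_y$ near $J^*$ and $\Theta_y\in\T$. The actions will stay in a small compact interval around $J^*$ on which $E''\ne0$.

\begin{defn}
A \emph{uniformly localized torus} with frequency vector $\nu$ and constants $\eta,r,C$ is a map $\theta\mapsto(J(\theta),\Theta(\theta))$ on $\T^\Lambda$ such that the families
$$
V(x)+E'(J_x(\theta))-\nu_x,\qquad e^{i\Theta_x(\theta)}-e^{i\theta_x}
$$
are $(\eta,r)$-local, and every curve $t\mapsto(J,\Theta)(\theta+t\nu)$ is a $(C,r)$-stable solution of Hamilton's equations.
\end{defn}

\begin{thm}\label{t.general}
There are $b,r,\eps_0>0$, depending only on $d,E,\Phi,J^*$, such that for $0<\eps\le\eps_0$ and every $V:\Lambda\to\R$ the following holds, with $\eta=\eps^{1/100}$ and a constant $C$ independent of $\Lambda$ and $V$.
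\begin{itemize}
\item[(a)] If $\Lambda$ is finite, then \eqref{e.ham} has a family of uniformly localized tori with nonresonant frequency vectors obeying $|\nu_x-V(x)-E'(J^*)|\le b/2$. Their union is compact. In the coordinates $(E'(J_x),\Theta_x)$, its volume is at least
$$
\exp(-\eps^{1/500}|\Lambda|)\,(2\pi b)^{|\Lambda|}.
$$
\item[(b)] If $\Lambda=\Z^d$, then \eqref{e.ham} has a uniformly localized torus with a nonresonant frequency vector obeying the same bound.
\end{itemize}
\end{thm}

This applies to \eqref{e.nls} with $\beta\neq0$ and any potential, through $u_x=\sqrt{J_x}e^{-i\Theta_x}$. It also applies to the rotor and $\phi^4$ lattices
$$
\sum_x\frac{p_x^2}2-\sum_{x,j}\cos(q_{x+e_j}-q_x),\qquad
\sum_x\Big(\frac{p_x^2}2+\frac{q_x^4}4+\frac{mq_x^2}2\Big)+\sum_{x,j}\frac{(q_{x+e_j}-q_x)^2}2 .
$$
In these three models any fixed coupling is allowed, provided the energy per site is large. Indeed, the substitutions $u\to\lambda u$, $p\to\lambda p$, and $(q,p)\to(\lambda q,\lambda^2p)$, respectively, with a change of time, produce \eqref{e.ham} with $\eps$ of order $\lambda^{-2}$. For the $\phi^4$ lattice one uses the action of the quartic oscillator, so that $E(J)=cJ^{4/3}$.

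The volume bound in (a) has a consequence for statistical mechanics. Call a probability measure $\mu$ on the infinite phase space \emph{stationary} if $\int\{F,H\}\,d\mu=0$ for every smooth $F$ of finitely many variables.

\begin{coro}\label{c.state}
Let $V=0$ and $0<\eps\le\eps_0$. There is a stationary, translation invariant probability measure $\mu$ for \eqref{e.ham} on $\Z^d$ that is supported on uniformly localized tori. Its marginal on every cube $X$ is absolutely continuous, with relative entropy at most $C|X|$ with respect to normalized Liouville measure on a product of compact annuli.
\end{coro}

For the three models above, $\mu$ is not a mixture of Gibbs states, since it confines every action to a bounded interval. Derivations of hydrodynamic equations require that all translation invariant stationary states of finite entropy per site be such mixtures. This property, called macroscopic ergodicity, is either assumed or enforced by adding noise; see \cite{ffl,ovy}. The corollary shows that it fails for the rotor lattice, the $\phi^4$ lattice, and \eqref{e.nls} with $V=0$, in every dimension and at every coupling. We make no claim about the ergodicity of the Gibbs states themselves.

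\section{Limit-Periodic Potentials and Cantor Groups}\label{s.cantor}

All estimates will be carried out in finite volume. This section explains how to pass to the limit. The description of limit-periodic potentials by Cantor groups is taken from \cite{a,dg}.

Choose open subgroups $\Omega_1\supset\Omega_2\supset\cdots$ that form a neighborhood basis of $0\in\Omega$, and let $\Gamma_n=\{x:T^x0\in\Omega_n\}$. Then $\Lambda_n=\Z^d/\Gamma_n$ is isomorphic to $\Omega/\Omega_n$, so functions on $\Lambda_n$ may be viewed as continuous functions on $\Omega$. Since the action is free, the length of the shortest nonzero vector of $\Gamma_n$ tends to infinity.

\begin{lemma}\label{l.ascoli}
Let $w^n:\Lambda_n\to[-1,1]$. Suppose that for every $\eta>0$ there is $i$ such that $\|w^n(\cdot+y)-w^n\|\le\eta$ for all $y\in\Gamma_i$ and all $n$. Then a subsequence of $(w^n)$ converges in $C(\Omega,\R)$.
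\end{lemma}

\begin{proof}
The set $\{T^y0:y\in\Gamma_i\}$ is dense in $\Omega_i$. Hence the $w^n$ are equicontinuous on $\Omega$, and the Arzel\`a--Ascoli theorem applies.
\end{proof}

\begin{lemma}\label{l.limit}
Let $\Gamma_n\subset\Z^d$ be any subgroups of finite index whose shortest nonzero vectors tend to infinity. Suppose that on each $\Z^d/\Gamma_n$ we have a torus as in Theorem~\ref{t.main} or Theorem~\ref{t.general}, with constants independent of $n$. If the potentials and frequency vectors converge pointwise, then a subsequence of the tori converges to a torus on $\Z^d$ with the same constants.
\end{lemma}

\begin{proof}
For large $n$, a given finitely supported $k\in\Z^{\Z^d}$ can be identified with a mode on $\Z^d/\Gamma_n$ that has the same $\|k\|_x$. Pass to a subsequence along which all Fourier coefficients of the local families converge. The modes with $\|k\|_x>R$ contribute at most $\eta e^{-rR}$. So the limiting families are $(\eta,r)$-local, and each component converges uniformly.

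The equation at a site involves finitely many sites, so its integrated form passes to the limit. The linearized equations have finite range and uniformly bounded coefficients, once the diagonal terms $V(x)$ in \eqref{e.ham} have dropped out by differentiation. Their Dyson series therefore converge uniformly in $n$ for fixed $t$, and each term has a limit. Thus \eqref{e.stable} persists.
\end{proof}

\section{Frequencies That Are Distal on Average}\label{s.distal}

In this section and the next, $\Lambda$ is finite and $s=1/40$. No constant depends on $\Lambda$.

We consider series $F=\sum_\alpha F_\alpha e_\alpha$ in the monomials $e_\alpha=I^me^{ik\cdot\theta}$, where $\alpha=(m,k)\in\Z_{\ge0}^\Lambda\times\Z^\Lambda$. The coefficients are bounded holomorphic functions of some parameters, and $|F_\alpha|$ denotes the supremum over the parameter domain. Put $\supp\alpha=\supp m\cup\supp k$ and
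$$
|\alpha|=|m|+|k|+\diam\supp\alpha,\qquad|\alpha|_x=|m|+|k|+\diam(\{x\}\cup\supp\alpha).
$$
Observables and Hamiltonians, the latter modulo constants, will be measured respectively by
$$
\|G\|_{x,\lambda}=\sum_\alpha|G_\alpha|^se^{\lambda|\alpha|_x},\qquad
\|F\|_\lambda=\max_x\sum_{\alpha:\,x\in\supp\alpha}|F_\alpha|^se^{\lambda|\alpha|}.
$$
Both are subadditive, and both are multiplied by $|c|^s$ when the series is multiplied by $c$. Since $s<1$,
\begin{equation}\label{e.lone}
\sum_\alpha|G_\alpha|e^{40\lambda|\alpha|_x}\le\|G\|_{x,\lambda}^{40},
\end{equation}
and similarly for $\|F\|_\lambda$. In particular, series of finite norm are analytic near $\{\|I\|\le1\}\times\T^\Lambda$. Our convention is $\{F,G\}=\partial_\theta F\cdot\partial_IG-\partial_IF\cdot\partial_\theta G$.

The usual termwise estimate of a Lie series fails in these norms, because $1/q!$ turns into $(1/q!)^s$. We use multiplicativity instead.

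\begin{lemma}\label{l.lie}
Let $0<\sigma\le1$, $\lambda\ge3\sigma$, $\|\chi\|_\lambda\le\sigma^2/3$, and $\cL=\{\cdot,\chi\}$. Then
\begin{equation}\label{e.lie1}
\sum_{q\ge1}\|\cL^qG/q!\|_{x,\lambda-2\sigma}\le3\sigma^{-2}\|\chi\|_\lambda\|G\|_{x,\lambda}.
\end{equation}
Moreover, if $|c_q|\le1$, then
\begin{equation}\label{e.lie2}
\Big\|\sum_{q\ge1}c_q\cL^qF/q!\Big\|_{\lambda-3\sigma}\le C_d\,\sigma^{-d-2}\|\chi\|_\lambda\|F\|_\lambda .
\end{equation}
\end{lemma}

\begin{proof}
Put $\lambda'=\lambda-2\sigma$. Call $I_y$ and $e^{\pm i\theta_y}$ the generators at $y$. Each has $\|g\|_{y,\lambda'}=e^{\lambda'}$. Let $\Xi_n$ be the maximum of $e^{-\lambda'}\sum_{q\le n}\|\cL^qg/q!\|_{y,\lambda'}$ over all $y$ and all generators $g$ at $y$. Then $\Xi_0=1$.

The monomial $e_\alpha$ is a product of $|m|+|k|$ generators at sites $y_i\in\supp\alpha$. For any indices $\alpha_i$,
$$
\Big|\sum_i\alpha_i\Big|_x\le\diam(\{x\}\cup\supp\alpha)+\sum_i|\alpha_i|_{y_i}.
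$$
By the Leibniz rule, the formal series $\sum_qt^q\cL^qe_\alpha/q!$ is the product of the corresponding series for the generators. Hence
\begin{equation}\label{e.mono}
\sum_{q=1}^n\|\cL^qe_\alpha/q!\|_{x,\lambda'}\le e^{\lambda'|\alpha|_x}\big(\Xi_n^{|\alpha|}-1\big).
\end{equation}

Let $\kappa=3\|\chi\|_\lambda/\sigma\le\sigma$. We claim that $\Xi_n\le1+\kappa$ for all $n$. For a generator $g$ at $y$, only terms of $\chi$ whose support contains $y$ contribute to $\cL g$. Since $|\alpha|^s\le\sigma^{-1}e^{\sigma|\alpha|}$, we have
$$
\|\cL g\|_{y,\lambda-\sigma}\le e^{\lambda-\sigma}\sigma^{-1}\|\chi\|_\lambda .
$$
Assume the claim for $n$, so that $\Xi_n\le e^\sigma$. Applying \eqref{e.mono} to the monomials of $\cL g$ gives
$$
\sum_{q=0}^n\|\cL^q(\cL g)/(q+1)!\|_{y,\lambda'}\le\|\cL g\|_{y,\lambda'+\sigma}\le e^{\lambda'}\kappa .
$$
This is the claim for $n+1$. By convexity, $(1+\kappa)^{|\alpha|}-1\le(\kappa/\sigma)e^{\sigma|\alpha|}$. So \eqref{e.lie1} follows from \eqref{e.mono}.

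For \eqref{e.lie2}, assign each monomial of $F$ to one site of its support. This writes $F=\sum_xF^x$ with $\|F^x\|_{x,\lambda}\le\|F\|_\lambda$. Apply \eqref{e.lie1} to each $F^x$. If $y\in\supp\alpha$, then
$$
e^{(\lambda-3\sigma)|\alpha|}\le e^{(\lambda-2\sigma)|\alpha|_x}e^{-\sigma|x-y|}.
$$
It remains to use $\sum_xe^{-\sigma|x-y|}\le C_d\sigma^{-d}$.
\end{proof}

We now fix the scales. Given a small $\delta>0$, put
$$
\delta_j=\delta^{(5/4)^j},\qquad\gamma_j=\delta_j^9,\qquad K_j=\lfloor\delta_j^{-1/(10d)}\rfloor .
$$
Let $h_0=1$. For $j\ge1$, let $h_j$ be the power of $2$ in $(\delta_j^8/2,\delta_j^8]$. Note that $h_{j+1}\le\delta_j^{10}$.

\begin{defn}
Let $Q\subset\R^\Lambda$ be a closed cube of side $h_j$, and let $\|P\|_\lambda\le\delta_j$. Divide $Q$ into closed cubes of side $h_{j+1}$. One of these, with center $c$, is \emph{good} if it does not touch the boundary of $Q$ and the following hold.
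\begin{itemize}
\item[(G1)] The part of $P$ formed by the terms with $k\ne0$, $|\alpha|\le K_j$, and $|k\cdot c|<\gamma_j$ has $\|\cdot\|_\lambda$-norm at most $\delta_j^{7/4}$.
\item[(G2)] $|k\cdot c|\ge\gamma_j$ whenever $k\neq0$ and $|k|+\diam\supp k\le j$.
\end{itemize}
\end{defn}

Condition (G1) takes the place of distality. Condition (G2) serves only to make the final frequency vector nonresonant.

We use the Lov\'asz local lemma in the following form \cite[Chapter~5]{as}. Suppose each of $n$ events is mutually independent of all but at most $D$ of the others and has probability at most $p(1-p)^D$. Then with probability at least $(1-p)^n$ none of them occurs.

\begin{lemma}\label{l.good}
If $\delta$ is small in terms of $d$, then the good cubes fill a fraction at least $(1-2\delta_j^{1/5})^{|\Lambda|}$ of $Q$. Suppose in addition that $S$ is a subgroup of $\Lambda$ whose nonzero elements have length greater than $2K_j$, and that the center of $Q$ and the numbers $|P_\alpha|$ are invariant under translation by $S$. Then some good cube has an $S$-invariant center.
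\end{lemma}

\begin{proof}
Choose $c$ uniformly among the centers of the cubes that do not touch the boundary. The coordinates of $c$ are independent. Each takes at least $h_j/(2h_{j+1})$ values, spaced by $h_{j+1}$. If $k_y\ne0$ and the other coordinates are fixed, at most $3\gamma_j/h_{j+1}$ values of $c_y$ give $|k\cdot c|<\gamma_j$. Thus
\begin{equation}\label{e.prob}
\mathbb P(|k\cdot c|<\gamma_j)\le6\gamma_j/h_j\le12\delta_j .
\end{equation}

Let $B_x$ be the event that the sum at $x$ in the norm in (G1) exceeds $\delta_j^{7/4}$, or that (G2) fails for some $k$ with $x\in\supp k$. The expectation of that sum is at most $12\delta_j^2$. The number of $k$ in question is at most $(2(2j+1)^d+1)^j\le\delta_j^{-3/4}$. Markov's inequality and a union bound give $\mathbb P(B_x)\le24\delta_j^{1/4}$.

Since $j\le K_j$, the event $B_x$ depends only on the coordinates within distance $K_j$ of $x$. The local lemma therefore applies with $D=(4K_j+1)^d\le5^d\delta_j^{-1/10}$ and $p=\delta_j^{1/5}$. The cubes not touching the boundary fill the fraction $(1-2h_{j+1}/h_j)^{|\Lambda|}$ of $Q$, and the first claim follows.

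For the second, choose $c$ uniformly among the $S$-invariant centers of such cubes. Distinct sites in a ball of radius $K_j$ lie in distinct cosets of $S$, so \eqref{e.prob} still holds for all relevant $k$. Moreover, $B_x$ depends only on the coset of $x$. Apply the local lemma to the events indexed by $\Lambda/S$.
\end{proof}

\section{A KAM Theorem That Is Uniform in the Volume}\label{s.kam}

Let $Q_0\subset\R^\Lambda$ be a closed cube of side $1$ with center $c_0$, and let $\cO_0=\{a\in\C^\Lambda:\|a-c_0\|<1\}$. Let $\cZ$ be a point or a polydisc with real center. We consider
$$
H(I,\theta;a,z)=a\cdot I+P(I,\theta;a,z),\qquad(a,z)\in\cO_0\times\cZ,
$$
where $P$ is real for real arguments. For $\rho>0$ and a function $R$ on $\T^\Lambda$, write $|R|_x=\sum_k|R_k|e^{40\rho\|k\|_x}$.

\begin{thm}\label{t.kam}
Let $\rho>0$, let $\delta$ be sufficiently small in terms of $d$ and $\rho$ only, and suppose that $\|P\|_{2\rho}\le\delta$. Then there is a compact set $\sF\subset Q_0$ of measure at least $\exp(-\delta^{1/6}|\Lambda|)$ with the following properties.

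For every $\nu\in\sF$ there is a holomorphic map $A(\nu,\cdot):\cZ\to\cO_0$, real for real $z$, with $\|A(\nu,z)-\nu\|\le\delta$. For real $z$ there is a map $Y_{\nu,z}:\T^\Lambda\to\{\|I\|\le1\}\times\T^\Lambda$ such that all curves $t\mapsto Y_{\nu,z}(\theta+t\nu)$ are orbits of $H(\cdot\,;A(\nu,z),z)$. Furthermore:
\begin{itemize}
\item[(i)] If $k\ne0$ and $n=|k|+\diam\supp k$, then $|k\cdot\nu|\ge\gamma_n/2$.
\item[(ii)] If $G$ is a series with parameters in $\cO_0\times\cZ$ and $\|G\|_{x,2\rho}\le M$, then
$$
R_\nu(\theta)=G(Y_{\nu,z}(\theta);A(\nu,z),z)-G(0,\theta;\nu,z)
$$
obeys $|R_\nu|_x\le M^{40}\delta$ and $|R_\nu-R_{\nu'}|_x\le M^{40}\delta\|\nu-\nu'\|$ for $\nu,\nu'\in\sF$.
\item[(iii)] The orbits above are $(C,10\rho)$-stable, with $C=C(d,\rho)$.
\item[(iv)] Suppose $c_0=0$, translations of $\Lambda$ act on $\cZ$ by permuting coordinates, and $P$ is invariant under simultaneous translation of $I,\theta,a,z$. Let $S_0\supset S_1\supset\cdots$ be subgroups of $\Lambda$ such that the nonzero elements of $S_j$ have length greater than $2K_j$. Then some $\nu\in\sF$ obeys $\|\nu(\cdot+y)-\nu\|\le h_{j+1}$ for all $j$ and all $y\in S_j$.
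\end{itemize}
\end{thm}

\begin{proof}
Put $\sigma_j=2^{-j-3}\min(\rho,1)$, $\rho_0=2\rho$, and $\rho_{j+1}=\rho_j-3\sigma_j>\rho$. For small $\delta$, any fixed positive power of $\delta_j$ absorbs constants and fixed powers of $\sigma_j^{-1}$, uniformly in $j$. We use this without comment, and we suppress $z$.

\medskip
\noindent\textit{The inductive step.} Suppose we have a cube $Q_j$ of side $h_j$ and center $c_j$, and a real Hamiltonian $H_j=a\cdot I+P_j$ with parameters in $\cO_j=\{\|a-c_j\|<h_j\}$, such that
$$
\|P_j\|_{\rho_j}\le\delta_j .
$$
For $j=0$ we take $H_0=H$. Let $Q_{j+1}$ be any good cube for $P_j$, with center $c_{j+1}$. Split
$$
P_j=v(a)\cdot I+N+N'+N''+W .
$$
Here $W$ contains the terms with $|m|\ge2$, and $v(a)\cdot I$ those with $|m|=1$ and $k=0$. The remaining terms have $|m|\le1$ and $k\neq0$. They go into $N''$ if $|\alpha|>K_j$, into $N'$ if $|\alpha|\le K_j$ and $|k\cdot c_{j+1}|<\gamma_j$, and into $N$ otherwise. By (G1) and the choice of $K_j$,
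$$
\|N'\|_{\rho_{j+1}}\le\delta_j^{7/4},\qquad\|N''\|_{\rho_{j+1}}\le e^{-\sigma_jK_j}\delta_j\le\delta_j^{7/4}.
$$

Restrict the parameters to $\|a-c_{j+1}\|<2h_{j+1}$. There, every mode of $N$ has $|k\cdot a|\ge\gamma_j-2K_jh_{j+1}\ge\gamma_j/2$. Define $\chi$ by $\chi_\alpha=N_\alpha/(ik\cdot a)$. Then $\chi$ is real, $\{a\cdot I,\chi\}=-N$, and
$$
\|\chi\|_{\rho_j}\le(2/\gamma_j)^s\delta_j\le2\delta_j^{31/40}.
$$
By \eqref{e.lone}, the time-one map $\phi$ of $\chi$ sends $\{\|I\|\le1/2\}$ into $\{\|I\|\le1\}$. Composition with $\phi$ is given by the Lie series, which converges by Lemma~\ref{l.lie}. Hence
\begin{gather*}
H_j\circ\phi=(a+v(a))\cdot I+W+N'+N''+N''',\\
N'''=\sum_{q\ge1}\Big(\frac{\cL^qP_j}{q!}-\frac{\cL^qN}{(q+1)!}\Big).
\end{gather*}
By \eqref{e.lie2}, $\|N'''\|_{\rho_{j+1}}\le C\sigma_j^{-d-2}\delta_j^{71/40}\le\delta_j^{7/4}$.

Next we adjust the parameters. Cauchy's estimate on complex lines shows that a holomorphic function on $\cO_j$ that is bounded by $M$ has Lipschitz constant at most $4M/h_j$ on $\{\|a-c_j\|\le3h_j/4\}$. This bound does not involve the dimension. Since $\|v\|\le\delta_j^{40}$, the contraction principle solves $a+v(a)=a'$ for $a'\in\cO_{j+1}$. The solution $a=\varphi_j(a')$ is holomorphic, real for real $a'$, and obeys $\|\varphi_j(a')-a'\|\le\delta_j^{40}$.

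Finally we rescale the actions by $\mu_j=\delta_j^{15}$. Put
$$
\psi_j(I,\theta;a')=\big(\phi(\mu_jI,\theta;\varphi_j(a'));\varphi_j(a')\big),\qquad H_{j+1}=\mu_j^{-1}H_j\circ\psi_j .
$$
Then $H_{j+1}=a'\cdot I+P_{j+1}$. The rescaling multiplies a coefficient by $\mu_j^{|m|-1}$, and $\mu_j^s=\delta_j^{3/8}$. Therefore
$$
\|P_{j+1}\|_{\rho_{j+1}}\le\delta_j^{3/8}\delta_j+3\delta_j^{-3/8}\delta_j^{7/4}=4\delta_j^{11/8}\le\delta_{j+1}.
$$
This closes the induction.

\medskip
\noindent\textit{The frequencies.} Carry out the step for all good cubes. Let $\sF$ be the intersection over $j$ of the union of all cubes $Q_j$ so obtained. By Lemma~\ref{l.good}, its measure is at least
$$
\prod_j(1-2\delta_j^{1/5})^{|\Lambda|}\ge\exp(-\delta^{1/6}|\Lambda|).
$$
Since good cubes avoid the boundaries of their parents, each $\nu\in\sF$ lies in a unique nested sequence of cubes. Property (i) follows from (G2) at step $n$.

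In the setting of (iv), suppose that $c_j$ and $P_j$ are $S_j$-invariant. By Lemma~\ref{l.good} we may choose $c_{j+1}$ to be $S_j$-invariant. The step then commutes with $S_j$, so $P_{j+1}$ is $S_j$-invariant too, and we can continue. The resulting $\nu$ is within $h_{j+1}/2$ of $c_{j+1}$. This proves (iv).

\medskip
\noindent\textit{Convergence.} Let $\Psi_j=\psi_0\circ\cdots\circ\psi_{j-1}$, and let $G$ be as in (ii). Put $G_j=G\circ\Psi_j$ and $g_j(\theta;a)=G_j(0,\theta;a)$. For complex parameters these are defined by the Lie series. By \eqref{e.lie1}, composition with $\phi$ changes $G_j$ by a series of norm at most $\delta_j^{3/4}\|G_j\|_{x,\rho_j}$. Rescaling and reparametrization do not increase norms. So $\|G_j\|_{x,\rho_j}\le2M$ for all $j$. By \eqref{e.lone} and Cauchy's estimate, for $a\in\cO_{j+1}$,
\begin{equation}\label{e.incr}
|g_{j+1}(\cdot\,;a)-g_j(\cdot\,;a)|_x\le CM^{40}\big(\delta_j^{30}+\delta_j^{40}/h_j\big)\le CM^{40}\delta_j^{30}.
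\end{equation}
Taking for $G$ the functions $a_x-(c_0)_x$, $I_x$, and $e^{i\theta_x}$, we see that $\Psi_j(0,\theta;\nu)$ converges to a limit $(Y_\nu(\theta);A(\nu))$. The convergence is uniform in $z$ and holds in $C^1$ with respect to $\theta$. Summing \eqref{e.incr} gives the bound on $A$ and the first bound in (ii).

For the second bound, let $\nu$ and $\nu'$ lie in the same $Q_j$ but in different cubes at the next level. Then $\|\nu-\nu'\|\ge h_{j+2}\ge\delta_j^{13}$. The increments \eqref{e.incr} with index $i<j$ are the same functions for $\nu$ and $\nu'$, and they have Lipschitz constant at most $CM^{40}\delta_i^{30}/h_{i+1}\le CM^{40}\delta_i^{20}$ on $Q_j$. Those with $i\ge j$ add up to at most $CM^{40}\delta_j^{30}\le CM^{40}\delta_j^{17}\|\nu-\nu'\|$. This proves (ii).

For fixed real parameters, $\Psi_j$ multiplies the symplectic form by $\mu_0\cdots\mu_{j-1}$. It thus carries the vector field of $H_j$ to that of $H$. At $I=0$ and $a=\nu$, the former is $(0,\nu)+O(\delta_j^{40})$. The derivatives of $\Psi_j$ in $(I,\theta)$ are bounded at $I=0$, because $\|G_j\|_{x,\rho_j}\le2M$. Letting $j\to\infty$, we find that $Y_\nu(\theta+t\nu)$ is an orbit. The torus is Lagrangian, being a $C^1$ limit of Lagrangian tori.

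\medskip
\noindent\textit{Stability.} We use the standard triangular form of the linearized flow along a Lagrangian torus; compare \cite{lgjv}. Let $D$ and $B$ be the derivatives in $\theta$ of the action and angle components of $Y_\nu$. By (ii) and \eqref{e.lone}, the $(x,y)$ entries of $D$, of $B-1$, and of $\partial_I^2H$ are $O(\delta e^{-20\rho|x-y|})$. Hence $D$, $B^{\pm1}$, $\partial_I^2H$, and their transposes are bounded in the Banach algebra of matrices with norm $\max_x\sum_y|X_{xy}|e^{10\rho|x-y|}$.

Write a solution of the linearized equation as $(Dp+q,Bp)$, with $D$ and $B$ evaluated at $\theta+t\nu$. The columns of $(D,B)$ are also solutions, and $B^{\mathsf T}D$ is symmetric. Conservation of the symplectic form therefore says that $B^{\mathsf T}q$ is constant. The equation for the angles reduces to $B\dot p=(\partial_I^2H)q$. Integrating it gives (iii).
\end{proof}

\section{Proofs of the Main Results}

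We need one fact about the linear problem.

\begin{lemma}\label{l.inverse}
Let $\Lambda$ be finite and let $V,V'$ be real potentials. Suppose that for each $y\in\Lambda$ the operators $\eps\Delta+V$ and $\eps\Delta+V'$ have eigenvectors with eigenvalues $\nu_y$ and $\nu'_y$, both within $\ell^1$-distance $1/10$ of the unit vector at $y$. Then $\|V-V'\|\le2\|\nu-\nu'\|$.
\end{lemma}

\begin{proof}
Choose $y$ where $|V-V'|$ is largest, and call the two eigenvectors $\psi$ and $\psi'$. By self-adjointness,
$$
\sum_x(V(x)-V'(x))\psi_x\overline{\psi'_x}=(\nu_y-\nu'_y)\sum_x\psi_x\overline{\psi'_x}.
$$
The product $\psi\overline{\psi'}$ is within $\ell^1$-distance $0.21$ of the unit vector at $y$. Hence $0.79\|V-V'\|\le1.21\|\nu-\nu'\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
We first work on $\Lambda=\Lambda_n$, as defined in Section~\ref{s.cantor}. Substitute $u_x=(\xi_x+\sqrt\eps I_x)^{1/2}e^{-i\theta_x}$. Then \eqref{e.nls} has the Hamiltonian $a\cdot I+P$, where $a=V+\beta\xi$ and
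$$
P=\sqrt\eps\sum_x\Big(\frac\beta2I_x^2+2\sum_{j=1}^d\sqrt{(\xi_x+\sqrt\eps I_x)(\xi_{x+e_j}+\sqrt\eps I_{x+e_j})}\,\cos(\theta_x-\theta_{x+e_j})\Big).
$$
We regard $a$ and $z=(\beta,\xi)$ as independent parameters, with $c_0=0$ and $\cZ=\{|\beta|<2,\ \|\xi-1\|<1/20\}$. Take $\rho=r$ and $\delta=\eps^{1/81}$. For small $\eps$ we have $\|P\|_{2\rho}\le C\eps^{1/80}\le\delta$, so Theorem~\ref{t.kam} applies.

Let $i(j)$ be the least index for which all nonzero vectors of $\Gamma_{i(j)}$ are longer than $2K_j$. It does not depend on $n$. Let $S_j$ be the image of $\Gamma_{i(j)}$ in $\Lambda_n$. Part (iv) gives $\nu=\nu^n\in\sF$ with
\begin{equation}\label{e.per}
\|\nu^n(\cdot+y)-\nu^n\|\le h_{j+1}\qquad\text{for all }j\text{ and all }y\in\Gamma_{i(j)}.
\end{equation}
Apply (ii) to $G=u_x$. For all real $(\beta,\xi)\in\cZ$ we obtain a map $U$ such that $U_x(\theta)-\sqrt{\xi_x}e^{-i\theta_x}$ is $(C\delta,40r)$-local, and $U(\theta+t\nu)$ solves \eqref{e.nls} with the potential
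\begin{equation}\label{e.pot}
A(\nu,\beta,\xi)-\beta\xi .
\end{equation}

We must remove the dependence of this potential on $\beta$. At $\beta=0$, the coefficient of $e^{-i\theta_y}$ in $U$ is an eigenvector of $\eps\Delta+A(\nu,0,\xi)$ with eigenvalue $\nu_y$. It is within $\ell^1$-distance $1/10$ of the unit vector at $y$. By Lemma~\ref{l.inverse}, $A(\nu,0,\xi)$ is independent of real $\xi$. Call it $V^n$. The same lemma, applied to $V^n$ and its translates, shows that $V^n$ obeys \eqref{e.per} with $2h_{j+1}$ on the right. Both $\nu^n$ and $V^n$ take values in $[-1,1]$.

For real $\xi$, the function
$$
X(\beta,\xi)=\frac{A(\nu,\beta,\xi)-V^n}{\beta}
$$
extends holomorphically to $|\beta|<2$, and $\|X\|\le\delta$ by the Schwarz lemma. It is continuous in $\xi$, and real for real $\beta$. Given $\beta\in[-1,1]$, Brouwer's theorem therefore yields a real $\xi$ with $\xi=1+X(\beta,\xi)$, where $1$ is the constant vector. For this $\xi$ we have $\|\xi-1\|\le\delta$, and the potential \eqref{e.pot} equals $V^n-\beta$. Consequently, $e^{-i\beta t}U(\theta+t\nu)$ solves \eqref{e.nls} with the potential $V^n$.

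For small $\eps$, the family $U_x-e^{-i\theta_x}$ is $(\eta,r)$-local. The change of variables from $(I,\theta)$ to $u$ acts site by site, so (iii) gives $(C,r)$-stability. The constant depends on $\eps$ but not on $n$ or $\beta$.

By Lemma~\ref{l.ascoli}, along a subsequence $V^n\to f$ and $\nu^n\to g$ in $C(\Omega,\R)$. Now fix $\omega$ and $\beta$. The sequences $x\mapsto V^n(T^x\omega)$ and $x\mapsto\nu^n(T^x\omega)$ arise from the finite-volume data by a common translation, and they converge to $V_\omega$ and $\nu_\omega$. Lemma~\ref{l.limit} gives the torus. The bounds in Theorem~\ref{t.kam}(i) pass to the limit, so $\nu_\omega$ is nonresonant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.general}]
Let $\Lambda$ be finite. Choose $w>0$ so that $E$ and $\Phi_0$ are holomorphic and bounded for $|J_y-J^*|<w$ and $|\mathrm{Im}\,\Theta_y|<w$, and $E'$ is injective there. Choose $b>0$ so that the inverse of $E'$ maps the disc of radius $2b$ about $E'(J^*)$ into $\{|J-J^*|<w/2\}$. Put $(c_0)_x=(V(x)+E'(J^*))/b$. For $a\in\cO_0$, define $\xi_x(a)$ by
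$$
V(x)+E'(\xi_x(a))=ba_x .
$$
Substitute $J=\xi(a)+\sqrt\eps I$ and $\Theta=\theta$, and divide the Hamiltonian by $b\sqrt\eps$. This multiplies time by $b$. Up to a constant, we obtain $a\cdot I+P$, where $P$ is a sum of local terms. Their Fourier--Taylor coefficients are $O(\sqrt\eps\,(C\sqrt\eps)^{(|m|-2)_+}e^{-w|k|})$. With $\rho=sw/4$ and $\delta=\eps^{1/81}$, we again have $\|P\|_{2\rho}\le C\eps^{1/80}\le\delta$.

Apply Theorem~\ref{t.kam} with $\cZ$ a point. The parameter $a$ only fixes the origin of the action coordinates. So every $\nu\in\sF$ gives a torus of the one Hamiltonian \eqref{e.ham}, with frequency vector $b\nu$. Use (ii) for the observables $e^{i\theta_x}$ and $(V(x)+E'(J_x))/b-(c_0)_x$. The value of the latter at $I=0$ is $a_x-(c_0)_x$. Together with (i) and (iii), this shows that the tori are uniformly localized, with $r=10\rho$ and nonresonant frequencies.

The same estimates show that the map
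$$
\sF\times\T^\Lambda\ni(\nu,\theta)\mapsto\big((V+E'(J))/b,\ \Theta\big)
$$
differs from the identity by a map with Lipschitz constant $C\delta$ in the supremum metric. Its image is thus compact, and its inverse has Lipschitz constant at most $(1-C\delta)^{-1}$. Lebesgue measure is a multiple of Hausdorff measure for this metric. Hence the image has volume at least
$$
(1-C\delta)^{2|\Lambda|}\exp(-\delta^{1/6}|\Lambda|)(2\pi)^{|\Lambda|}\ge\exp(-\eps^{1/500}|\Lambda|)(2\pi)^{|\Lambda|}.
$$
This proves (a).

For (b), restrict $V$ to growing cubes centered at the origin, impose periodic boundary conditions, and choose one torus from (a) in each. Pass to a subsequence along which the frequency vectors converge pointwise. Then apply Lemma~\ref{l.limit} and Theorem~\ref{t.kam}(i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.state}]
Let $\Lambda=(\Z/n!\Z)^d$. Let $\pi$ be normalized Liouville measure on the product of the annuli $\{|J_x-J^*|\le w\}\times\T$. The union of the tori in Theorem~\ref{t.general}(a) is invariant under the flow and has $\pi$-measure at least $e^{-C|\Lambda|}$. Condition $\pi$ on this set and average over translations. By Liouville's theorem, the resulting measure $\mu_n$ is stationary. Its density with respect to $\pi$ is at most $e^{C|\Lambda|}$, so its relative entropy is at most $C|\Lambda|$.

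Relative entropy with respect to a product measure is superadditive. For large $n$, translates of a given cube $X$ tile $\Lambda$. So the marginal of $\mu_n$ on $X$ has relative entropy at most $C|X|$.

Let $\mu$ be a weak limit point of the $\mu_n$, extended periodically. It is translation invariant. It is stationary because $\{F,H\}$ is a continuous local function. The entropy bound persists by lower semicontinuity. Every point of $\supp\mu$ is a pointwise limit of points on finite-volume tori, and hence lies on a uniformly localized torus by Lemma~\ref{l.limit}.
\end{proof}

\section{Open Problems}

We close with three questions that our results leave open.

The potential in Theorem~\ref{t.main} is constructed along with the tori. Theorem~\ref{t.general} allows any potential, but it requires the nonlinearity to dominate the coupling.

\medskip

\textit{Problem 1.} For a typical independent random potential and fixed $\eps$, does \eqref{e.nls} have invariant tori with a positive density of excited sites and arbitrarily small amplitude?

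\medskip

The fraction of phase space that we show to be filled by tori is exponentially small in the volume. This is enough for Corollary~\ref{c.state}, but it says nothing about typical initial data.

\medskip

\textit{Problem 2.} Are the Gibbs states of the rotor lattice ergodic under the time evolution? If so, does a version of macroscopic ergodicity hold for states that are close to a Gibbs state in relative entropy per site?

\medskip

Finally, our proof starts from uncoupled oscillators. The Fermi--Pasta--Ulam chain at low energy is instead close to an integrable system with extended modes.

\medskip

\textit{Problem 3.} Does the Fermi--Pasta--Ulam chain have KAM tori at a fixed small energy per particle, uniformly in its length?

\begin{thebibliography}{99}

\bibitem{am} M.\ Aizenman, S.\ Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, \textit{Commun.\ Math.\ Phys.} \textbf{157} (1993), 245--278.

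\bibitem{as} N.\ Alon, J.\ Spencer, \textit{The Probabilistic Method}, 4th ed., Wiley, 2016.

\bibitem{a} A.\ Avila, On the spectrum and Lyapunov exponent of limit periodic Schr\"odinger operators, \textit{Commun.\ Math.\ Phys.} \textbf{288} (2009), 907--918.

\bibitem{bw} J.\ Bourgain, W.-M.\ Wang, Quasi-periodic solutions of nonlinear random Schr\"odinger equations, \textit{J.\ Eur.\ Math.\ Soc.} \textbf{10} (2008), 1--45.

\bibitem{cp} L.\ Chierchia, P.\ Perfetti, Second order Hamiltonian equations on $\T^\infty$ and almost-periodic solutions, \textit{J.\ Differential Equations} \textbf{116} (1995), 172--201.

\bibitem{c} V.\ Chulaevsky, Uniform Anderson localization, unimodal eigenstates and simple spectra in a class of ``haarsh'' deterministic potentials, arXiv:1307.7047.

\bibitem{dg} D.\ Damanik, Z.\ Gan, Limit-periodic Schr\"odinger operators with uniformly localized eigenfunctions, \textit{J.\ Anal.\ Math.} \textbf{115} (2011), 33--49.

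\bibitem{lgjv} R.\ de la Llave, A.\ Gonz\'alez, \`A.\ Jorba, J.\ Villanueva, KAM theory without action-angle variables, \textit{Nonlinearity} \textbf{18} (2005), 855--895.

\bibitem{dj} R.\ del Rio, S.\ Jitomirskaya, Y.\ Last, B.\ Simon, Operators with singular continuous spectrum, IV, \textit{J.\ Anal.\ Math.} \textbf{69} (1996), 153--200.

\bibitem{dghp} W.\ De Roeck, L.\ Giacomin, F.\ Huveneers, O.\ Pro\'sniak, Absence of normal heat conduction in strongly disordered interacting quantum chains, arXiv:2408.04338.

\bibitem{dfp} D.\ Dolgopyat, B.\ Fayad, J.\ Paradela, Kolmogorov invariant torus theorem for weakly interacting particles I: full dimensional tori, preprint (2024).

\bibitem{fls} E.\ Fontich, R.\ de la Llave, Y.\ Sire, Construction of invariant whiskered tori by a parameterization method, Part II, \textit{J.\ Differential Equations} \textbf{259} (2015), 2180--2279.

\bibitem{ffl} J.\ Fritz, T.\ Funaki, J.\ L.\ Lebowitz, Stationary states of random Hamiltonian systems, \textit{Probab.\ Theory Related Fields} \textbf{99} (1994), 211--236.

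\bibitem{fsw} J.\ Fr\"ohlich, T.\ Spencer, C.\ E.\ Wayne, Localization in disordered, nonlinear dynamical systems, \textit{J.\ Stat.\ Phys.} \textbf{42} (1986), 247--274.

\bibitem{gyz} J.\ Geng, J.\ You, Z.\ Zhao, Localization in one-dimensional quasi-periodic nonlinear systems, \textit{Geom.\ Funct.\ Anal.} \textbf{24} (2014), 116--158.

\bibitem{i} J.\ Z.\ Imbrie, On many-body localization for quantum spin chains, \textit{J.\ Stat.\ Phys.} \textbf{163} (2016), 998--1048.

\bibitem{ma} R.\ S.\ MacKay, S.\ Aubry, Proof of existence of breathers for time-reversible or Hamiltonian networks of weakly coupled oscillators, \textit{Nonlinearity} \textbf{7} (1994), 1623--1643.

\bibitem{ovy} S.\ Olla, S.\ R.\ S.\ Varadhan, H.-T.\ Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, \textit{Commun.\ Math.\ Phys.} \textbf{155} (1993), 523--560.

\bibitem{p} J.\ P\"oschel, Examples of discrete Schr\"odinger operators with pure point spectrum, \textit{Commun.\ Math.\ Phys.} \textbf{88} (1983), 447--463.

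\bibitem{p2} J.\ P\"oschel, Small divisors with spatial structure in infinite dimensional Hamiltonian systems, \textit{Commun.\ Math.\ Phys.} \textbf{127} (1990), 351--393.

\bibitem{p3} J.\ P\"oschel, A lecture on the classical KAM theorem, \textit{Proc.\ Sympos.\ Pure Math.} \textbf{69} (2001), 707--732.

\bibitem{w} C.\ E.\ Wayne, The KAM theory of systems with short range interactions, I and II, \textit{Commun.\ Math.\ Phys.} \textbf{96} (1984), 311--344.

\end{thebibliography}

\end{document}
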